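\documentclass[12pt]{article}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Ury}{\mathbb U}
\newcommand{\X}{\mathbb X}
\newcommand{\bb}{\mathbf b}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\conv}{\overline{\mathrm{conv}}\,}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defin}[1]{\textbf{\textit{#1}}}

\title{Unitary and Banach representations of the isometry groups of arbitrary Urysohn spaces}
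\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the irreducible unitary representations of the isometry group of every countable Urysohn space, whatever its set of distances, and show that these groups are of type I. The classification extends to all continuous representations, bounded or not, on Banach spaces that do not contain $\ell^1$. It fails on $\ell^1$. We determine which of these groups have property (T), and we classify the unitary representations of the isometry groups of all complete separable Urysohn spaces. We also prove that the isometry group of the Urysohn space $\Ury$ has no non-trivial representation on a Banach space not containing $\ell^1$, which answers a question of Glasner and Megrelishvili.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega$ be a metric space with at least two points, and let $\Delta$ be the set of its distances. We call $\Omega$ a \defin{Urysohn space} if it has the following properties:
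\begin{enumerate}
\item (\emph{universality}) it contains a copy of each finite metric space with distances in $\Delta$,
\item (\emph{ultrahomogeneity}) each finite partial isometry of $\Omega$ is the restriction of an element of $\Isom(\Omega)$.
\end{enumerate}
The distance sets of countable Urysohn spaces are characterized by the four values condition \cite{DLPS}, and those of complete separable ones were determined by Sauer \cite{Sauer}. As in \cite{Conant}, we also allow metrics with values in a \defin{distance monoid} $R$, that is, a commutative monoid with a total order which is compatible with addition and has least element $0$. The monoid $(\R_+,+)$ gives the \emph{ordinary} Urysohn spaces, and $(\R_+,\max)$ gives the ultrametric ones. For countable $\Omega$, the group $G=\Isom(\Omega)$ carries the permutation topology. The pointwise stabilizers $G_A$ of finite sets form a basis of neighborhoods of the identity.

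Barritault, Jahel and Joseph \cite[Thm.~1.1]{BJJ24} classified the unitary representations of $G$ when $\Omega$ is ordinary and $\Delta$ is a subsemigroup of $\R_+$, possibly truncated at one of its elements. This covers the rational Urysohn space $\Q\Ury$. The irreducible representations are then induced from stabilizers of finite sets of points. For general $\Delta$, points must be replaced by blocks.

A \defin{radius} is a non-empty set $I\subseteq\Delta$ such that $s\in I$ whenever $r\in I$, $s\in\Delta$ and $s\leq 2r$. The condition $d(x,y)\in I$ then defines an equivalence relation, whose classes we call \defin{blocks} of radius $I$. Singletons and $\Omega$ are the trivial blocks, and the spaces of \cite{BJJ24} have no others. For $\Delta=\Q\cap([0,1]\cup[3,4])$, the closed unit balls are blocks too. A \defin{configuration} is a non-empty finite set $\bb$ of pairwise disjoint blocks. We write $G_{\{\bb\}}$ for its stabilizer and $G_\bb$ for the subgroup preserving each of its members. Both are open, and $G_{\{\bb\}}/G_\bb$ is finite.

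\begin{theorem}[see Theorems \ref{thm.classification} and \ref{thm.unitary}]\label{intro.unitary}
Let $\Omega$ be a countable Urysohn space over any distance monoid, and let $G=\Isom(\Omega)$.
\begin{enumerate}
\item The irreducible unitary representations of $G$ are exactly the representations $\Ind_{G_{\{\bb\}}}^G(\sigma)$, with $\bb$ a configuration and $\sigma$ an irreducible representation of $G_{\{\bb\}}/G_\bb$. The pair $(\bb,\sigma)$ is unique up to conjugacy.
\item The group $G$ is of type I.
\item All unitary representations of $G$ are direct sums of irreducible ones if and only if $\Omega$ has countably many blocks. This holds for every ordinary $\Omega$.
\end{enumerate}
\end{theorem}

Besides \cite{BJJ24}, the case of finite $\Delta$ falls under Tsankov's theorem on oligomorphic groups \cite{Tsankov}, and Neretin \cite{Neretin} obtained a classification of this form, in terms of balls, for the complete ultrametric Urysohn spaces. The class of groups treated in \cite{BJJ24} was enlarged in \cite{BJJ25}. That work requires weak elimination of imaginaries, which rules out non-trivial blocks.

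All these results concern Hilbert spaces. Our main result is that neither a scalar product nor a bound on the operators is needed. Write $\ind$ for induction with finite supports. Completions of such a module, of which $\Ind$ is an example, are defined in Section \ref{sec.background}.

\begin{theorem}[see Theorem \ref{thm.classification}]\label{intro.banach}
Let $G$ be as above, and let $\pi$ be a strongly continuous representation of $G$ on a Banach space not containing $\ell^1$. Then $\pi$ is irreducible if and only if it is a completion of $\ind_{G_{\{\bb\}}}^G(\sigma)$ for a pair $(\bb,\sigma)$ as in Theorem \ref{intro.unitary}. This pair is unique up to conjugacy. If there are finitely many radii, as for $\Q\Ury$, then $\pi$ is always the closed span of its irreducible subrepresentations.
\end{theorem}

This applies to all reflexive spaces, to $c_0$ and to all spaces with separable dual. It is false for $\ell^1$ (Remark \ref{rem.sharp}).

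Property (T), which holds for the groups of \cite{BJJ24}, can fail in our setting. We determine exactly when.

\begin{theorem}[see Theorem \ref{thm.T}]\label{intro.T}
The group $G$ has property (T) if and only if some two points of $\Omega$ lie in no common proper block. In that case $G$ has a Kazhdan set with two elements, and every continuous affine action of $G$ on a Banach space not containing $\ell^1$ has a fixed point.
\end{theorem}

For \emph{isometric} affine actions of $\Isom(\Z\Ury)$ on \emph{reflexive} spaces, where $\Z\Ury$ is the integral Urysohn space, the fixed point property is due to Rosendal \cite{Rosendal}.

In Section \ref{sec.complete} we turn to complete separable ordinary Urysohn spaces, whose isometry groups carry the topology of pointwise convergence for the metric. We classify their unitary representations (Theorem \ref{thm.complete}). For the classical Urysohn space $\Ury$ and the Urysohn sphere $\Ury_1$, we prove the following.

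\begin{theorem}[see Theorem \ref{thm.U}]\label{intro.U}
In every strongly continuous Banach representation of $\Isom(\Ury)$ or $\Isom(\Ury_1)$, the orbit of each non-invariant vector contains a sequence equivalent to the canonical basis of $\ell^1$.
\end{theorem}

Glasner and Megrelishvili \cite[Question~7.10]{GM} asked whether every Polish group, or equivalently $\Isom(\Ury)$, embeds in the linear isometry group of a Banach space not containing $\ell^1$. By Theorem \ref{intro.U}, the answer is negative. It was known that the isometric representations of these two groups on reflexive spaces are trivial \cite{Pestov,BJJ24}. The closest result is due to Ibarluc\'ia \cite{Ibarlucia}: a tame function on $\Isom(\Ury_1)$ which is uniformly continuous \emph{on both sides} is constant. This does not decide the question, because matrix coefficients on spaces without $\ell^1$ may be uniformly continuous on one side only.

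\paragraph{Outline of the proof.} In \cite{BJJ24}, the classification is derived from \emph{dissociation}, the identity $p_Ap_B=p_{A\cap B}$ between projections onto invariant vectors. We follow this plan and prove the following form of dissociation.

\begin{theorem}[see Proposition \ref{prop.ergodic} and Theorem \ref{thm.dissociation}]\label{intro.dissociation}
Let $G$ and $\pi$ be as in Theorem \ref{intro.banach}. For $A\subseteq\Omega$ finite and non-empty, the closed convex hull of each orbit $\pi(G_A)\xi$ contains a unique $G_A$-invariant vector $p_A\xi$. The $p_A$ are commuting bounded projections. The range of $p_{A_1}\cdots p_{A_n}$ is the space of invariant vectors for the group of isometries that preserve each block meeting all the $A_i$.
\end{theorem}

We use no approximation by oligomorphic groups and no earlier classification. There are two geometric ingredients. The first is a symmetric family of embeddings of $\Omega$ into itself, along which we average to construct $p_A$. Amalgamation of countable structures was already used to obtain dissociation in \cite{BJJ25}, following \cite{Tsankov24}. The second shows that two nearby relative positions of finite sets can be arranged along any bipartite graph, so that a matrix coefficient separating them produces a copy of $\ell^1$. This idea comes from the treatment of $\Ury_1$ by Ben Yaacov and Tsankov \cite[Ex.~6.4]{BT} and Ibarluc\'ia \cite{Ibarlucia}. We carry out both constructions with maxima and minima only, which is why $\Delta$ may be arbitrary.

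\section{Background on Banach representations}\label{sec.background}

Banach spaces are complex. A \defin{representation} $\pi$ of a topological group $G$ on a Banach space $E$ is a homomorphism into the group of bounded invertible operators such that all the maps $g\mapsto\pi(g)\xi$ are continuous. We do not assume that $\sup_g\|\pi(g)\|$ is finite. It is irreducible if $E\neq0$ and the only closed invariant subspaces are $0$ and $E$.

\begin{definition}
The representation $\pi$ is \defin{tame} if $(\pi(g_n)\xi)_n$ has a weakly Cauchy subsequence whenever $\xi\in E$ and $\sup_n\|\pi(g_n)\|<\infty$.
\end{definition}

\begin{theorem}[Rosenthal \cite{Rosenthal}, Dor \cite{Dor}]\label{thm.Rosenthal}
A bounded sequence in a Banach space has a subsequence which is either weakly Cauchy or equivalent to the canonical basis of $\ell^1$.
\end{theorem}

Thus all representations on spaces not containing $\ell^1$ are tame. In particular, unitary representations are tame. We will use the following elementary fact on symmetric sequences.

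\begin{lemma}\label{lem.averages}
Let $(\xi_k)_{k\in\N}$ be a sequence in $E$ with a weakly Cauchy subsequence. Assume that there is $K$ such that $\|\sum c_k\xi_{s(k)}\|\leq K\|\sum c_k\xi_k\|$ for all permutations $s$ of $\N$ and all finitely supported scalar sequences $(c_k)$. Then the averages $\xi_F=|F|\inv\sum_{k\in F}\xi_k$ converge in norm as $|F|\to\infty$.
\end{lemma}

\begin{proof}
Let $(\xi_{k_n})$ be weakly Cauchy and let $\eps>0$. By Mazur's theorem, some convex combination $\sum_{n<N}t_n(\xi_{k_{2n}}-\xi_{k_{2n+1}})$ has norm at most $\eps$. Let $F,F'$ be disjoint finite sets of size at least $N$. Averaging over all injections that send the $N$ indices $k_{2n}$ into $F$ and the $N$ indices $k_{2n+1}$ into $F'$, we get $\|\xi_F-\xi_{F'}\|\leq K\eps$. If $F$ and $F'$ intersect, comparison with a third set gives the bound $2K\eps$.
\end{proof}

Let $H\leq G$ be open and let $\sigma$ be a unitary representation of $H$ on a finite-dimensional space $V$. The group $G$ acts by left translation on
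\[\mathcal E=\{f\colon G\to V\ :\ f(gh)=\sigma(h\inv)f(g)\text{ for all }g\in G,\ h\in H\}.\]
Let $\ind_H^G(\sigma)$ be the submodule of functions supported on finitely many cosets of $H$. A representation of $G$ on $E$ is a \defin{completion} of $\ind_H^G(\sigma)$ if $E$ can be identified with a $G$-submodule of $\mathcal E$ so that evaluations are continuous and $\ind_H^G(\sigma)$ is a dense subspace of $E$. The norm $(\sum_{gH}\|f(g)\|^2)^{1/2}$ yields the unitary representation $\Ind_H^G(\sigma)$.

\section{Geometry of countable Urysohn spaces}\label{sec.geometry}

Until the end of Section \ref{sec.T}, $\Omega$ is a countable Urysohn space over a distance monoid $R$, with distance set $\Delta$ and isometry group $G$. The letters $A,B,C$ denote non-empty finite subsets of $\Omega$. Universality and ultrahomogeneity give the usual \emph{extension property}: if $Y$ is a countable $\Delta$-valued pseudometric space, then every distance-preserving map from a finite subset of $Y$ to $\Omega$ extends to a distance-preserving map $Y\to\Omega$.

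\subsection{Blocks and bouquets}

A \defin{chain} is a finite sequence in $\Delta$ in which any two consecutive terms are each at most twice the other. Being joined by a chain is an equivalence relation on $\Delta$. Its classes are convex: if $r<t<s$, a chain from $r$ to $s$ has consecutive terms $v,w$ with $v\leq t\leq w\leq2v$. So the set $\Lambda$ of classes is totally ordered, with least element $0=\{0\}$. Let $\rho(x,y)\in\Lambda$ be the class of $d(x,y)$, and put $\rho(x,B)=\min_{b\in B}\rho(x,b)$. The triangle inequality gives
\[\rho(x,z)\leq\max(\rho(x,y),\rho(y,z)).\]
Radii correspond to non-empty initial segments of $\Lambda$. Two blocks are therefore nested or disjoint. An element $g\in G$ preserves a block $\beta$ as soon as $g\beta$ meets $\beta$.

\begin{lemma}\label{lem.copies}
Let $(Y,d)$ be a pseudometric space and let $\alpha\colon Y^2\to R$ be symmetric, with
\[d(u,v)\leq\alpha(u,v)\leq d(u,w)+\alpha(w,v)\quad\text{for all }u,v,w\in Y.\]
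Define the distance from $(u,k)$ to $(v,l)$ to be $d(u,v)$ if $k=l$ and $\alpha(u,v)$ otherwise. This is a pseudometric on $Y\times\N$.
\end{lemma}

\begin{proof}
Besides the hypotheses, the only inequalities needed are $d(u,v)\leq\alpha(u,v)\leq\alpha(u,w)+\alpha(w,v)$. They follow from the hypotheses since $d\leq\alpha$.
\end{proof}

\begin{definition}
Put $\kappa_B(u,v)=\max(d(u,v),d(u,B),d(v,B))$. A \defin{bouquet} over $B$ is a countably infinite family $(e_k)$ of isometric embeddings $\Omega\to\Omega$ fixing $B$ pointwise, such that $d(e_ku,e_lv)=\kappa_B(u,v)$ for all $u,v\in\Omega$ and $k\neq l$.
\end{definition}

\begin{lemma}\label{lem.bouquet}
There is a bouquet $(e_k)_{k\in\N}$ over $B$. Any such bouquet has the following properties.
\begin{enumerate}
\item The family $(e_le_k)_{(l,k)\in\N^2}$ is a bouquet over $B$.
\item Given $u,c\in\Omega$, we have $\rho(e_ku,c)=\max(\rho(u,c),\rho(u,B))$ for all but at most one $k$.
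\end{enumerate}
Moreover, every block disjoint from $B$ has an infinite $G_B$-orbit.
\end{lemma}

\begin{proof}
The kernel $\kappa_B$ is $\Delta$-valued and satisfies the hypothesis of Lemma \ref{lem.copies}. Map the resulting space $\Omega\times\N$ into $\Omega$, extending $(b,0)\mapsto b$ for $b\in B$. As $\kappa_B(b,b)=0$, this gives a bouquet.

For the first item, note that $d(e_ku,B)=d(u,B)$. Hence $\kappa_B(e_ku,e_{k'}v)=\kappa_B(u,v)$ for all $k,k'$, which handles indices $(l,k),(l',k')$ with $l\neq l'$. The case $l=l'$ is clear.

For the second, let $\lambda=\rho(u,B)=\rho(u,b)$ with $b\in B$. The block $\{x:\rho(x,b)\leq\lambda\}$ contains $u$ and all the $e_ku$. If $c$ lies outside it, then $\rho(e_ku,c)=\rho(u,c)>\lambda$. Otherwise $\rho(u,c)\leq\lambda$ and $\rho(e_ku,c)\leq\lambda$. The last inequality is strict for at most one $k$, because $\rho(e_ku,e_lu)=\lambda$ for $k\neq l$.

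Finally, if $u$ lies in a block of radius $I$ disjoint from $B$, then the points $e_ku\in G_Bu$ are at mutual distance $d(u,B)\notin I$.
\end{proof}

\subsection{Bounded generation of stabilizers}

Melleray \cite{Melleray} and Slutsky \cite{Slutsky} studied the groups generated by pointwise stabilizers in Urysohn spaces. We need a statement of this kind in which the length of words is independent of the smaller stabilizer.

Sums of distances need not lie in $\Delta$, so in this subsection we replace $R$ by a completion of $\Delta$, in the spirit of \cite{Conant}. Let $\widehat\Delta$ be the set of non-empty initial segments of $\Delta$, ordered by inclusion, with
\[I+J=\{r\in\Delta: r\leq s+t\text{ for some }s\in I,\ t\in J\}.\]
If $d(x,y)\leq s+t$ with $s,t\in\Delta$, there is $z\in\Omega$ with $d(x,z)\leq s$ and $d(z,y)\leq t$. Indeed, we can take $z\in\{x,y\}$ if $d(x,y)\leq\max(s,t)$, and use the extension property otherwise. So the relation $d\in I+J$ on $\Omega$ is the composite of the relations $d\in I$ and $d\in J$. It follows that $+$ is associative, and $\widehat\Delta$ is a distance monoid. We identify $r\in\Delta$ with $\Delta\cap[0,r]$. For $r,s,t\in\Delta$, the inequality $r\leq s+t$ has the same meaning in $R$ and in $\widehat\Delta$. By definition of the sum,
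\begin{equation}\label{eq.approx}
\text{if }r\in\Delta\text{ and }r\leq I+J,\text{ then }r\leq t+J\text{ for some }t\in I.
\end{equation}

\begin{lemma}\label{lem.rounding}
Let $\delta$ be a $\widehat\Delta$-valued pseudometric on a finite set. There is a $\Delta$-valued pseudometric on this set which agrees with $\delta$ on every pair whose $\delta$-distance is in $\Delta$.
\end{lemma}

\begin{proof}
Suppose that $\delta(x,y)\notin\Delta$. By \eqref{eq.approx} and finiteness, there is $t\in\Delta$ with $t\leq\delta(x,y)$ such that $\delta(u,v)\leq\delta(u,x)+t+\delta(y,v)$ for every ordered pair with $\delta(u,v)\in\Delta$. Adding an edge of length $t$ between $x$ and $y$ gives the path pseudometric
\[\delta'(u,v)=\min\bigl(\delta(u,v),\ \delta(u,x)+t+\delta(y,v),\ \delta(u,y)+t+\delta(x,v)\bigr).\]
It keeps the distances that were in $\Delta$, and $\delta'(x,y)=t$. We conclude by induction on the number of pairs whose distance is not in $\Delta$.
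\end{proof}

\begin{proposition}\label{prop.generation}
Let $B\subseteq C$, and let $f\in G$ satisfy $d(u,fv)=\kappa_B(u,v)$ for all $u,v\in C$. Then $G_B=(G_CfG_C)^{4|B|}$.
\end{proposition}

Such an $f$ exists: take $g_0\inv g_1$, where $g_0,g_1\in G$ agree on $C$ with two members of a bouquet over $B$.

\begin{proof}
Since $\kappa_B(b,b)=0$ for $b\in B$, we have $f\in G_B$, which gives one inclusion. For the other, recall that two finite $\widehat\Delta$-valued pseudometric spaces can be glued along a common non-empty subspace $Z$, with new distances $\min_{z\in Z}(d(y,z)+d(z,y'))$.

Let $n=2|B|$. Take disjoint copies $C_0,\dots,C_n$ of $C$, put the distances $\kappa_B$ between consecutive copies, and glue the spaces $C_k\sqcup C_{k+1}$ one after the other. Call the result a \emph{ladder}. In it, the distance from $u\in C_0$ to $v\in C_n$ is the least value of $\sum_{k<n}\kappa_B(u_k,u_{k+1})$ over sequences $u=u_0,\dots,u_n=v$ in $C$. We claim that this distance is
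\[\theta(u,v)=\min_{b\in B}\bigl(d(u,b)+d(b,v)\bigr).\]
Taking $u_1=\dots=u_{n-1}=b$ shows that it is at most $\theta(u,v)$. Conversely, in any sequence there are even indices $k<l$ such that $u_k$ and $u_l$ have a common nearest point $b\in B$. The steps $(u_k,u_{k+1})$ and $(u_{l-1},u_l)$ are different terms of the sum, which is therefore at least
\[d(u,u_k)+d(u_k,b)+d(b,u_l)+d(u_l,v)\geq\theta(u,v).\]

Now let $g\in G_B$. Glue a new copy $C'$ of $C$ to $C\cup gC$ along $B$. Regard $C$, $gC$ and $C'$ as formally disjoint copies of $C$, allowing zero distances. The distances between $C$ and $C'$ are given by $\theta$, and so are those between $C'$ and $gC$. We can thus glue a ladder by its ends to each of these two pairs. Apply Lemma \ref{lem.rounding} and map the result into $\Omega$, extending the inclusion of $C$ and $gC$. By ultrahomogeneity we obtain $g_0=1,g_1,\dots,g_{2n}=g$ in $G$ with $d(g_ku,g_{k+1}v)=\kappa_B(u,v)$ for $u,v\in C$. By ultrahomogeneity again, $g_k\inv g_{k+1}\in G_CfG_C$ for all $k<2n$.
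\end{proof}

\subsection{Relative positions of two tuples}

Fix two $G$-orbits $X$ and $Y$ of finite tuples. The \defin{position} of $(x,y)\in X\times Y$ is the matrix $D(x,y)=(d(x_i,y_j))_{i,j}$. It determines the $G$-orbit of $(x,y)$. We write $d_{ii'}=d(x_i,x_{i'})$, which does not depend on $x\in X$. Matrices are compared entrywise. Two positions $P\leq Q$ are \defin{adjacent} if there is $r\in\Delta$ such that $r\leq P_{ij}<Q_{ij}\leq2r$ whenever $P_{ij}\neq Q_{ij}$.

\begin{lemma}\label{lem.connect}
Let $P,Q$ be positions such that $P_{ij}$ and $Q_{ij}$ have the same class in $\Lambda$ for all $i,j$. Then $P$ and $Q$ are joined by a finite sequence of positions in which consecutive terms are adjacent, in one order or the other.
\end{lemma}

\begin{proof}
A $\Delta$-valued matrix $M$ is a position if and only if it satisfies
\[M_{ij}\leq d_{ii'}+M_{i'j}\qquad\text{and}\qquad d_{ii'}\leq M_{ij}+M_{i'j},\]
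together with the analogous conditions on the side of $Y$. Conditions of the first kind hold for constant matrices and are preserved by entrywise maxima and minima. Those of the second kind are preserved when $M$ increases. In particular $\max(P,Q)$ is a position, so we may assume $P\leq Q$. Then $M^t=\max(P,\min(Q,t))$ is a position for each $t\in\Delta$.

Choose a chain from $P_{ij}$ to $Q_{ij}$ for each $(i,j)$, and list all their terms as $t_0<\dots<t_m$. Then $M^{t_0}=P$ and $M^{t_m}=Q$. If $M^{t_k}$ and $M^{t_{k+1}}$ differ at $(i,j)$, then $P_{ij}\leq t_k<t_{k+1}\leq Q_{ij}$, and the two entries are $t_k$ and $t_{k+1}$. The chain chosen for $(i,j)$ has consecutive terms $v\leq t_k$ and $w\geq t_{k+1}$, so $t_{k+1}\leq 2v\leq2t_k$. Thus $M^{t_k}$ and $M^{t_{k+1}}$ are adjacent.
\end{proof}

\begin{lemma}\label{lem.mix}
Let $P\leq Q$ be adjacent positions and let $W\subseteq\N^2$. There are sequences $x^k\in X$ and $y^l\in Y$ such that $D(x^k,y^l)$ equals $P$ if $(k,l)\in W$, and $Q$ otherwise.
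\end{lemma}

\begin{proof}
Let $r$ witness adjacency and let $S=\{(i,j):P_{ij}\neq Q_{ij}\}$. Choose $x,x'\in X$ and $y\in Y$ with $D(x,y)=P$ and $D(x',y)=Q$. Put
\[T_{ii'}=\max\bigl(d(x_i,x'_{i'}),d(x'_i,x_{i'})\bigr),\qquad \alpha_{ii'}=\max\bigl(d_{ii'},\min(T_{ii'},r)\bigr).\]
The matrix $\alpha$ is symmetric and $\Delta$-valued. Since $T_{ii'}\leq d_{ii''}+T_{i''i'}$, it satisfies the hypothesis of Lemma \ref{lem.copies}. We claim that
\begin{equation}\label{eq.mix}
\alpha_{ii'}\leq P_{ij}+P_{i'j}\qquad\text{and}\qquad Q_{ij}\leq\alpha_{ii'}+P_{i'j}.
\end{equation}
The sum $P_{ij}+P_{i'j}$ is at least $d_{ii'}$. It is at least $r$ if $(i,j)$ or $(i',j)$ lies in $S$. If neither does, it is at least $T_{ii'}$, by the triangle inequality through $y_j$. This proves the first inequality.

If $(i,j)$ or $(i',j)$ lies outside $S$, then $Q_{ij}\leq d_{ii'}+P_{i'j}$ is a triangle inequality of $P$ or of $Q$. If both lie in $S$, then $Q_{ij}\leq2r\leq r+P_{i'j}$, and also $Q_{ij}=d(x'_i,y_j)\leq T_{ii'}+P_{i'j}$. This proves the second.

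Define $\alpha'$ in the same way on the side of $Y$. Take formal tuples $x^k$ and $y^l$, with the internal distances of $X$ and $Y$. Put the distances $\alpha$ between distinct $x^k$, the distances $\alpha'$ between distinct $y^l$, and $P$ or $Q$ between $x^k$ and $y^l$ as prescribed by $W$. Triangles contained in one side are handled by Lemma \ref{lem.copies}. Any other triangle either lies in a single pair $(x^k,y^l)$, or is handled by $P\leq Q$ and \eqref{eq.mix} or its analogue for $\alpha'$. We get a countable $\Delta$-valued pseudometric space, which we map into $\Omega$.
\end{proof}

\section{Dissociation of tame representations}

Let $\pi$ be a representation of $G$ on a Banach space $E$. We write $E_A$ for the space of $G_A$-invariant vectors.

\subsection{A mean ergodic theorem}

\begin{lemma}\label{lem.bounded}
For $a,b\in\Omega$ and $s\in\Delta$, the norm $\|\pi(g)\|$ is bounded on $\{g\in G:d(ga,b)\leq s\}$.
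\end{lemma}

\begin{proof}
After a left translation, we may assume $a=b$. By the Banach--Steinhaus theorem, $\pi$ is bounded along each sequence tending to the identity. Hence it is bounded on $G_C$ for some $C\ni a$. By Proposition \ref{prop.generation}, it is bounded on $G_a$. Fix $f\in G$ with $d(a,fa)=s$. If $d(ga,a)\leq s$, some point is at distance $s$ from both $a$ and $ga$, so $g\in(G_afG_a)^2$.
\end{proof}

Every isometric embedding $e\colon\Omega\to\Omega$ is a pointwise limit of elements $g_n\in G$, with $\Omega$ discrete. The operators $\pi(g_n)$ are uniformly bounded by Lemma \ref{lem.bounded}, and $g_m\inv g_n\to1$ as $m,n\to\infty$. So they converge strongly to an operator $\pi(e)$, which depends only on $e$. This extension of $\pi$ is multiplicative and strongly continuous. If $e$ fixes $B$ pointwise, we can take $g_n\in G_B$.

\begin{proposition}\label{prop.ergodic}
Assume that $\pi$ is tame. There is a bounded projection $p_B$ onto $E_B$ such that, for every $\xi\in E$ and every bouquet $(e_k)_{k\in\N}$ over $B$,
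\[p_B\xi=\lim_{n\to\infty}\frac1n\sum_{k<n}\pi(e_k)\xi.\]
Moreover $p_B\pi(g)=p_B$ for $g\in G_B$, and $p_B\xi$ is the only $G_B$-invariant vector in $\conv\pi(G_B)\xi$.
\end{proposition}

\begin{proof}
Let $K=\sup_{g\in G_B}\|\pi(g)\|$. If $(e_k)$ and $(e'_k)$ are bouquets over $B$, then $e_ku\mapsto e'_ku$ is a well-defined partial isometry fixing $B$. By ultrahomogeneity, there are $h_m\in G_B$ such that
\begin{equation}\label{eq.conjugate}
\pi(h_m)\pi(e_k)\longrightarrow\pi(e'_k)\quad\text{strongly as }m\to\infty,\text{ for every }k.
\end{equation}
A reordered bouquet is a bouquet, so $(\pi(e_k)\xi)_k$ satisfies the inequality in Lemma \ref{lem.averages}. It also has a weakly Cauchy subsequence, because $\pi$ is tame and its terms lie in the closure of $\pi(G_B)\xi$. Its averages therefore converge to a vector $\eta\in\conv\pi(G_B)\xi$.

We show that $\eta$ is $G_B$-invariant. The preceding argument applies to the bouquet $(e_le_k)_{l,k}$ as well. Averaging over $\{l\}\times\{0,\dots,n-1\}$ shows that the corresponding limit is $\pi(e_l)\eta$ for every $l$. Hence
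\[\pi(e_0)\eta=\pi(e_1)\eta.\]
Let $\eps>0$, and choose $C\supseteq B$ with $\|\pi(g)\eta-\eta\|\leq\eps$ for all $g\in G_C$. Let $g_0,g_1\in G_B$ agree on $C$ with $e_0,e_1$. Since $g_i\inv e_i$ fixes $C$ pointwise, $\|\pi(g_i)\eta-\pi(e_i)\eta\|\leq K\eps$. So $f=g_0\inv g_1$ satisfies $\|\pi(f)\eta-\eta\|\leq2K^2\eps$. By Proposition \ref{prop.generation}, each $g\in G_B$ is a product of $12|B|$ elements of $G_C\cup\{f\}\subseteq G_B$. Therefore
\[\|\pi(g)\eta-\eta\|\leq24|B|K^3\eps.\]
The constant does not depend on $C$, so $\eta\in E_B$.

Thus $p_B\colon\xi\mapsto\eta$ is a projection onto $E_B$ of norm at most $K$. For $g\in G_B$, apply \eqref{eq.conjugate} to the bouquet $e'_k=e_kg$. Since $\eta$ is invariant,
\[\Bigl\|\frac1n\sum_{k<n}\pi(e_k)\pi(g)\xi-\eta\Bigr\|\leq K\Bigl\|\frac1n\sum_{k<n}\pi(e_k)\xi-\eta\Bigr\|\longrightarrow0.\]
Hence $p_B\pi(g)=p_B$, and $p_B$ is constant on $\conv\pi(G_B)\xi$. This proves uniqueness, and shows that $p_B$ does not depend on the bouquet.
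\end{proof}

The last assertion has several consequences that we use freely. We have $\pi(g)p_B\pi(g)\inv=p_{gB}$. Closed invariant subspaces are stable under $p_B$. Finally, $p_B\to1$ strongly as $B$ increases to $\Omega$, so $\bigcup_BE_B$ is dense. If $\pi$ is unitary, $p_B$ is a contraction, hence an orthogonal projection.

\subsection{Products of the projections}

From now on $\pi$ is tame. Let $a$ be a tuple enumerating a set $A$, let $X=Ga$ and let $\xi\in E_A$. For $x=ga\in X$, put $\xi(x)=\pi(g)\xi$.

\begin{lemma}\label{lem.coefficient}
If $x,x'\in X$ satisfy $\rho(x_i,c)=\rho(x'_i,c)$ for all $i$ and all $c\in C$, then $p_C\xi(x)=p_C\xi(x')$.
\end{lemma}

\begin{proof}
Let $y$ enumerate $C$, let $Y=Gy$, and fix $\psi\in E^*$. The functional $\varphi=\psi\circ p_C$ is $G_C$-invariant. So $\varphi(\pi(h\inv g)\xi)$ depends only on the position $M=D(ga,hy)$; call it $\Phi(M)$. By Lemma \ref{lem.connect}, it suffices to prove that $\Phi(P)=\Phi(Q)$ for adjacent positions $P\leq Q$.

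Let $(W_l)_{l\in\N}$ enumerate the finite subsets of $\N$. Apply Lemma \ref{lem.mix} to $\{(k,l):k\in W_l\}$, and write $x^k=g_ka$ and $y^l=h_ly$. Both $d(g_ka_1,y^0_1)$ and $d(h_l\inv x^0_1,y_1)$ are at most $Q_{11}$. By Lemma \ref{lem.bounded}, the operators $\pi(g_k)$ and $\pi(h_l\inv)$ are uniformly bounded. In particular, the functionals $\varphi_l=\varphi\circ\pi(h_l\inv)$ form a bounded set. The value $\varphi_l(\pi(g_k)\xi)$ is $\Phi(P)$ for $k\in W_l$, and $\Phi(Q)$ otherwise.

By weak$^*$ compactness, for \emph{every} $S\subseteq\N$ there is a functional whose value at $\pi(g_k)\xi$ is $\Phi(P)$ for $k\in S$, and $\Phi(Q)$ otherwise. As $(\pi(g_k)\xi)_k$ has a weakly Cauchy subsequence, $\Phi(P)=\Phi(Q)$.
\end{proof}

\begin{theorem}\label{thm.dissociation}
In a tame representation of $G$, the projections $p_B$ commute. The range of $p_{B_1}\cdots p_{B_n}$ is the space of invariant vectors for the group of all $g\in G$ that preserve each block meeting all of $B_1,\dots,B_n$.
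\end{theorem}

\begin{proof}
Keep $A$, $a$, $X$ and $\xi$ as above. For $x\in X$ and a tuple $\lambda=(\lambda_i)$ in $\Lambda$, let
\[Z_C(x,\lambda)=\{z\in X:\rho(z_i,c)=\max(\rho(x_i,c),\lambda_i)\text{ for all }i\text{ and all }c\in C\}.\]
By Lemma \ref{lem.coefficient}, $p_C$ is constant on $\conv\xi(Z_C(x,\lambda))$. Since $p_C\to1$, the intersection of these convex sets over all $C$ has at most one element. When this element exists, we call it $\xi(x,\lambda)$. Clearly $\xi(x,0)=\xi(x)$ and $\pi(g)\xi(x,\lambda)=\xi(gx,\lambda)$. We claim that, whenever $\xi(x,\lambda)$ exists,
\begin{equation}\label{eq.product}
p_B\,\xi(x,\lambda)=\xi(x,\lambda'),\qquad\text{where }\lambda'_i=\max(\lambda_i,\rho(x_i,B)).
\end{equation}
Let $C\supseteq B$ and $z\in Z_C(x,\lambda)$, so that $\rho(z_i,B)=\lambda'_i$. Let $(e_k)$ be a bouquet over $B$. By Lemma \ref{lem.bouquet}, $e_kz\in Z_C(x,\lambda')$ for all but finitely many $k$. As $\pi(e_k)\xi(z)=\xi(e_kz)$, Proposition \ref{prop.ergodic} gives $p_B\xi(z)\in\conv\xi(Z_C(x,\lambda'))$. By linearity and continuity, the same holds for $p_B\xi(x,\lambda)$. The sets $Z_C$ decrease as $C$ grows, so \eqref{eq.product} follows.

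By induction,
\[p_{B_1}\cdots p_{B_n}\xi=\xi(a,\lambda),\qquad\text{where }\lambda_i=\max_s\rho(a_i,B_s).\]
This does not depend on the order of the $B_s$. Since $\bigcup_AE_A$ is dense, the projections commute, and the range of their product is $\bigcap_sE_{B_s}$.

Let $\xi$ belong to this range and take $A=B_1$, so that $\xi=\xi(a,\lambda)$. Each block $\{u:\rho(a_i,u)\leq\lambda_i\}$ meets all the $B_s$. If $g$ preserves these blocks, then $\rho(a_i,ga_i)\leq\lambda_i$ for all $i$, so $Z_C(ga,\lambda)=Z_C(a,\lambda)$ for all $C$. Hence $\pi(g)\xi=\xi$. The converse inclusion holds because the group in the statement contains every $G_{B_s}$.
\end{proof}

If all blocks are trivial, the theorem says that $p_Ap_B=p_{A\cap B}$ when $A$ meets $B$, and that $p_Ap_B$ projects onto the $G$-invariant vectors otherwise. For unitary representations, this is dissociation in the sense of \cite{BJJ24}.

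\section{Classification of representations}

\subsection{The spectrum of a tame representation}

Let $\pi$ be a tame representation on $E\neq0$, and let $\mathfrak B$ be the countable Boolean algebra of projections generated by the $p_A$. The \defin{spectrum} $\Sigma$ of $\pi$ is the set of Boolean homomorphisms $\chi\colon\mathfrak B\to\{0,1\}$ such that $\chi(p_A)=1$ for some $A$. It is open in the Stone space of $\mathfrak B$, hence locally compact and second countable. The sets $[q]=\{\chi\in\Sigma:\chi(q)=1\}$ form a basis. If $q\neq0$, then $qp_A\neq0$ for some $A$, so $[q]\neq\emptyset$. The group $G$ acts on $\mathfrak B$ by conjugation, and hence on $\Sigma$.

For a configuration $\bb$, write $\bb\preceq A$ if each member of $\bb$ meets $A$. By choosing one point in each member, one sees that
\begin{equation}\label{eq.recover}
\text{a block contains a member of }\bb\iff\text{it meets every }A\text{ with }\bb\preceq A.
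\end{equation}
So $\bb$ is determined by the sets $A$ with $\bb\preceq A$. Moreover, for fixed $A$, only finitely many translates $g\bb$ satisfy $g\bb\preceq A$, because a block is determined by its radius and one of its points.

\begin{lemma}\label{lem.spectrum}
For each $\chi\in\Sigma$ there is a unique configuration $\bb$ such that, for all $A$, $\chi(p_A)=1$ if and only if $\bb\preceq A$.
\end{lemma}

\begin{proof}
Let $\mathcal S=\{A:\chi(p_A)=1\}$ and fix $B\in\mathcal S$. For $b\in B$, the block
\[\beta_b=\{u:\rho(b,u)\leq\rho(b,A)\text{ for some }A\in\mathcal S\}\]
meets every $A\in\mathcal S$. The minimal blocks among the $\beta_b$ form a configuration $\bb$, and $\bb\preceq A$ for all $A\in\mathcal S$.

Conversely, let $\bb\preceq C$. Then $C$ meets each $\beta_b$, so there is $A_b\in\mathcal S$ with $\rho(b,C)\leq\rho(b,A_b)$. A block that meets $B$ and all the $A_b$ therefore meets $C$, and is preserved by $G_C$. By Theorem \ref{thm.dissociation}, the projection $q=p_B\prod_{b\in B}p_{A_b}$ satisfies $p_Cq=q$. As $\chi(q)=1$, we get $C\in\mathcal S$. Uniqueness follows from \eqref{eq.recover}.
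\end{proof}

We thus identify $\Sigma$, equivariantly, with a set of configurations. Each $G$-orbit meets each of the open sets $[p_A]$ in a finite set, and these sets cover $\Sigma$. Hence \emph{orbits are closed and discrete in $\Sigma$}. If $\bb\in\Sigma$ is isolated, let $q_\bb$ be the unique element of $\mathfrak B$ with $[q_\bb]=\{\bb\}$. Its range is stable under $G_{\{\bb\}}$.

\begin{lemma}\label{lem.isolated}
Let $\bb\in\Sigma$ be isolated. Then $G_\bb$ acts trivially on $q_\bb E$. If $(\sigma,V)$ is an irreducible subrepresentation of the finite group $G_{\{\bb\}}/G_\bb$ on $q_\bb E$, then the closed span $E'$ of $\pi(G)V$ is a completion of $\ind_{G_{\{\bb\}}}^G(\sigma)$. If $\pi$ is unitary, then $E'\simeq\Ind_{G_{\{\bb\}}}^G(\sigma)$.
\end{lemma}

\begin{proof}
Let $g\in G_\bb$, and let $A$ consist of one point from each member of $\bb$. Then $q_\bb\leq p_Ap_{gA}$. Consider a block $\gamma$ containing $a$ and $ga'$, where $a,a'\in A$. If $a\neq a'$, then $\gamma$ meets two members of $\bb$, so it contains both. In all cases $\gamma$ contains $a$ and $ga$, so $g\gamma=\gamma$. By Theorem \ref{thm.dissociation}, $g$ acts trivially on $q_\bb E$.

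For $\xi\in E'$, put $f_\xi(g)=q_\bb\pi(g\inv)\xi$. The projections $q_{\mathbf c}$, for $\mathbf c\in G\bb$, have pairwise products zero. So $f_\xi$ takes values in $V$, and the equivariant map $\xi\mapsto f_\xi$ sends the span of $\pi(G)V$ onto $\ind_{G_{\{\bb\}}}^G(\sigma)$. On $E'$, the projection $p_A$ is the finite sum of the $q_{\mathbf c}$ with $\mathbf c\in G\bb$ and $\mathbf c\preceq A$. Hence $f_\xi=0$ forces $p_A\xi=0$ for all $A$, and so $\xi=0$. Thus $E'$ is a completion. In the unitary case the $q_{\mathbf c}$ are mutually orthogonal, so the norm is that of $\Ind$.
\end{proof}

\begin{lemma}\label{lem.completion}
Let $\bb$ be a configuration and $\sigma$ an irreducible representation of $G_{\{\bb\}}/G_\bb$. In a tame completion $E$ of $\ind_{G_{\{\bb\}}}^G(\sigma)$, the projection $p_A$ is multiplication by the indicator function of $\{g:g\bb\preceq A\}$. Moreover, $E$ is irreducible and determines $(\bb,\sigma)$ up to conjugacy.
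\end{lemma}

\begin{proof}
Let $H=G_{\{\bb\}}$, and let $f$ be supported on one coset $gH$. If $g\bb\preceq A$, then $G_A\leq G_{g\bb}$ fixes $f$. Otherwise the $G_A$-orbit of $gH$ is infinite, by Lemma \ref{lem.bouquet}. The function $p_Af$ is a pointwise limit of convex combinations of $G_A$-translates of $f$. So its pointwise norm is supported on this orbit and is summable on $G/H$. Being $G_A$-invariant, it vanishes. The formula for $p_A$ follows by density and continuity of evaluations.

The finite sets $\{\mathbf c\in G\bb:\mathbf c\preceq A\}$ cover $G\bb$ and separate its points. Hence $\Sigma=G\bb$, and $q_\bb$ is multiplication by the indicator function of $H$. The action of $H$ on $q_\bb E$ is $\sigma$. This recovers $(\bb,\sigma)$ up to conjugacy.

A non-zero closed invariant subspace contains a function $f$ with $f(1)\neq0$, and it is stable under $q_\bb$. As $\sigma$ is irreducible, it contains $q_\bb E$, and hence the dense subspace $\ind_H^G(\sigma)$.
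\end{proof}

\subsection{The classification theorems}

\begin{theorem}\label{thm.classification}
Let $\pi$ be a tame representation of $G$.
\begin{enumerate}
\item It is irreducible if and only if it is a completion of $\ind_{G_{\{\bb\}}}^G(\sigma)$, for a configuration $\bb$ and an irreducible representation $\sigma$ of $G_{\{\bb\}}/G_\bb$. The pair $(\bb,\sigma)$ is unique up to conjugacy. If $\pi$ is moreover unitary, then $\pi\simeq\Ind_{G_{\{\bb\}}}^G(\sigma)$.
\item If there are finitely many radii, then $\pi$ is the closed span of its irreducible subrepresentations.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume that $\pi$ is irreducible, and let $q,q'\in\mathfrak B$ be non-zero. The span of $\pi(G)qE$ is dense, so $q'\pi(g)q\neq0$ for some $g$. Thus $[q']$ meets $g[q]$. By the Baire category theorem, $\Sigma$ has a dense orbit. Since orbits are closed and discrete, $\Sigma$ is discrete. Lemma \ref{lem.isolated} now shows that $\pi$ has the stated form. The converse and uniqueness are given by Lemma \ref{lem.completion}.

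If there are finitely many radii, each $[p_A]$ is finite. Then $\Sigma$ is discrete and each $p_A$ is a finite sum of projections $q_\bb$. Each $q_\bb E$ is spanned by irreducible subrepresentations of the finite group $G_{\{\bb\}}/G_\bb$. We conclude by Lemmas \ref{lem.isolated} and \ref{lem.completion}.
\end{proof}

\begin{theorem}\label{thm.unitary}
The group $G$ is of type I. Its unitary representations are all direct sums of irreducible ones if and only if $\Omega$ has countably many blocks. This is the case if $R=(\R_+,+)$.
\end{theorem}

\begin{proof}
\emph{Direct sums.} Each radius gives countably many blocks. If $R=(\R_+,+)$, a radius is an initial segment containing each set $\Delta\cap[2^n,2^{n+1}]$ that it meets, so there are countably many radii.

If there are countably many blocks, the spectrum of a non-zero unitary representation is countable and locally compact, so it has an isolated point. Lemmas \ref{lem.isolated} and \ref{lem.completion} provide an irreducible subrepresentation. Zorn's lemma then gives the decomposition.

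Otherwise, the radii form an uncountable closed subset of $2^\Delta$, which carries a non-atomic probability measure $\mu$. Fix $a\in\Omega$. The function
\[g\longmapsto\mu\{I:d(a,ga)\in I\}\]
is an average of indicator functions of subgroups containing $G_a$. So it is the diagonal coefficient of a $G_a$-invariant vector in some unitary representation. By Lemma \ref{lem.completion}, in an irreducible representation such a coefficient is a multiple of the indicator function of $\{g:d(a,ga)\in I\}$, for a single radius $I$. If our representation were a direct sum of irreducible ones, $\mu$ would agree with an atomic measure on the sets $\{I:r\in I\}$, $r\in\Delta$. This family is closed under finite intersections and generates the Borel sets, so $\mu$ would be atomic, a contradiction.

\emph{Type I.} Let $\pi$ be unitary, and let $\mathfrak A$ be the $C^*$-algebra generated by the operators $\pi(g)p_A$. Then $\mathfrak A''=\pi(G)''$, the $p_C$ form an approximate unit of $\mathfrak A$, and $\pi(G)$ consists of multipliers of $\mathfrak A$. Liminal $C^*$-algebras are of type I \cite[\S5.5]{Dixmier}. So it suffices to show that each irreducible representation $\tau$ of $\mathfrak A$ takes its values in the compact operators.

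Extend $\tau$ to multipliers and put $\pi'=\tau\circ\pi$. This unitary representation is continuous, since $\pi'(G_C)$ fixes the range of $\tau(p_C)$ and $\tau(p_C)\to1$ strongly. Let $p'_B$ be its projections. We show that $\tau(p_B)=p'_B$.

Let $(e_k)$ be a bouquet over $B$. By \eqref{eq.conjugate}, the scalar product $\langle\pi(e_k)\xi,\pi(e_l)\xi\rangle$ is the same for all $k\neq l$. It follows from Proposition \ref{prop.ergodic} that the vectors $\pi(e_k)\xi-p_B\xi$ are pairwise orthogonal and have norm at most $\|\xi\|$. So $\frac1n\sum_{k<n}\pi(e_k)\to p_B$ in operator norm. Given $C\supseteq B$, choose $g_k\in G_B$ agreeing with $e_k$ on $C$. Then $\frac1n\sum_{k<n}\pi(g_k)p_C\to p_B$ in $\mathfrak A$. Applying $\tau$, and Proposition \ref{prop.ergodic} for $\pi'$, we get $\tau(p_B)=p'_B\tau(p_C)$. Letting $C$ grow gives $\tau(p_B)=p'_B$.

Consequently $\tau(\mathfrak A)\subseteq\pi'(G)''$, so $\pi'$ is irreducible. By Theorem \ref{thm.classification} and Lemma \ref{lem.completion}, each $p'_B$ has finite rank. Thus $\tau(\mathfrak A)$ consists of compact operators.
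\end{proof}

\begin{remark}\label{rem.sharp}
Neither tameness nor universality can be dropped.

The space $\ell^1(\Q\Ury)$ is a completion of $\ind_{G_a}^G(1)$, yet the functions of sum zero form a closed invariant hyperplane $E$. The affine action on the functions of sum one has no fixed point. For $a\neq b$, the closed convex hull of the $G_a$-orbit of $\delta_a-\delta_b$ in $E$ contains no $G_a$-invariant vector. So Theorems \ref{intro.banach}, \ref{intro.T} and \ref{intro.dissociation} all fail on $\ell^1$.

The Euclidean plane over the real algebraic numbers is countable and ultrahomogeneous. Its isometry group is discrete and not virtually abelian, hence not of type I by Thoma's theorem.
\end{remark}

\section{Property (T) and fixed points}\label{sec.T}

A topological group has \defin{property (T)} if there are a compact set $Q$ and $\eps>0$ such that $\sup_{g\in Q}\|\pi(g)\xi-\xi\|\geq\eps\|\xi\|$ for every vector $\xi$ of every unitary representation $\pi$ without non-zero invariant vectors. We then call $(Q,\eps)$ a Kazhdan pair. The use of free subgroups below follows Bekka \cite{Bekka} and Evans--Tsankov \cite{ET}, as does \cite{BJJ24}.

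\begin{theorem}\label{thm.T}
The following are equivalent.
\begin{enumerate}
\item The set $\Lambda$ has a largest element.
\item The group $G$ has property (T).
\item For each $m\geq2$, there is a Kazhdan pair $(Q,\eps)$ with $|Q|=m$ and $\eps^2=2-2\sqrt{2m-1}/m$.
\item Every continuous affine action of $G$ on a Banach space not containing $\ell^1$ has a fixed point.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that (1) fails. Then $\Omega$ is the union of an increasing sequence of proper blocks. Their stabilizers $H_n$ are open, have infinite index by Lemma \ref{lem.bouquet}, and increase to $G$. The representation on $\bigoplus_n\ell^2(G/H_n)$ has no non-zero invariant vector, while each compact set lies in some $H_n$. So (2) fails. The continuous cocycle $g\mapsto(\delta_{gH_n}-\delta_{H_n})_n$ is unbounded, so (4) fails too.

Now assume (1), and fix $a,b$ with $\rho(a,b)$ maximal. The only block containing $a$ and $b$ is $\Omega$. So, in any tame representation, $p_{\{a\}}p_{\{b\}}$ projects onto the invariant vectors. An affine action on $E$ is the restriction to $E\times\{1\}$ of a representation on $E\oplus\mathbb C$, which is tame if $E$ does not contain $\ell^1$. The projections $p_A$ preserve the closed convex invariant set $E\times\{1\}$. Hence $p_{\{a\}}p_{\{b\}}(0,1)$ is a fixed point, which proves (4).

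It remains to prove (3), which implies (2). The maximal proper blocks form an infinite partition $\overline\Omega$ of $\Omega$. We construct $f_1,\dots,f_m\in G$ by back-and-forth. At each stage, the finite partial isometries $f_s$ induce partial injections of $\overline\Omega$. We require the multigraph with one edge $(\beta,f_s\beta)$ for each defined value to be a forest.

To add a point $u$ to the domain of $f_s$, let $\beta\in\overline\Omega$ contain $u$. If $\beta$ already meets the domain, any isometric extension leaves the graph unchanged. Otherwise, the block of any possible image of $u$ misses the range of $f_s$. By Lemma \ref{lem.bouquet} there are infinitely many choices for this block, and we take an isolated vertex different from $\beta$. Points are added to the range in the same way. In the limit the graph is a forest. So $Q=\{f_1,\dots,f_m\}$ freely generates a free group $F$ which acts freely on $\overline\Omega$. Being torsion-free, $F$ also acts freely on the non-empty finite subsets of $\overline\Omega$.

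Let $\pi$ be a unitary representation on $E\neq0$ without non-zero invariant vectors. Then $p_{\{a\}}p_{\{b\}}=0$, so $\{\Omega\}\notin\Sigma$. Send $\bb\in\Sigma$ to the non-empty finite set of those $\beta\in\overline\Omega$ that contain a member of $\bb$. This map is equivariant, and it is Borel by \eqref{eq.recover}. The spectral theorem gives an equivariant projection-valued measure on the Stone space of $\mathfrak B$, which is concentrated on $\Sigma$ because $p_A\to1$. Pushing it forward, we obtain $E=\bigoplus_TE^T$, where $T$ ranges over the non-empty finite subsets of $\overline\Omega$ and $\pi(g)E^T=E^{gT}$. So $\pi|_F$ is a multiple of the regular representation. By Kesten's theorem \cite{Kesten}, the operator $\frac1{2m}\sum_s(\pi(f_s)+\pi(f_s\inv))$ has norm $\sqrt{2m-1}/m$. Therefore $\frac1m\sum_s\|\pi(f_s)\xi-\xi\|^2\geq\eps^2\|\xi\|^2$ for all $\xi$.
\end{proof}

\section{Representations of $\Isom(\Ury)$ and of its variants}\label{sec.complete}

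Let $\X$ be a complete separable ordinary Urysohn space. Equip $\Gamma=\Isom(\X)$ with the topology of pointwise convergence for the metric, and fix a countable dense subgroup $\Gamma_0$.

Start from a countable dense subset of $\X$. Alternately close it under $\Gamma_0$ and add points realizing all one-point extensions of its finite subsets that use distances already present. After countably many steps we get a countable dense $\Gamma_0$-invariant subspace $\Omega$, which is Urysohn by back-and-forth. Let $\Delta$ be its distance set and $G=\Isom(\Omega)$. Extending isometries gives a continuous injective homomorphism $G\to\Gamma$ with dense image.

Suppose that $0$ is not isolated in $\Delta$. Choose positive $r_n\in\Delta$ tending to $0$, and finite sets $C_n$ increasing to $\Omega$. By Lemma \ref{lem.copies}, there are $g_n\in G$ with $d(u,g_nv)=\max(d(u,v),r_n)$ for all $u,v\in C_n$. Then
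\begin{equation}\label{eq.small}
g_n\to1\text{ in }\Gamma,\quad\text{and for each finite }A\subseteq\Omega,\ g_nA\cap A=\emptyset\text{ for large }n.
\end{equation}
Isometries with small displacement are used in a similar way in \cite[Sec.~6]{BJJ24}.

\begin{theorem}\label{thm.U}
Let $\X$ be $\Ury$ or $\Ury_1$, and let $\pi$ be a representation of $\Gamma$ on a Banach space $E$. If the orbit of $\xi\in E$ contains no sequence equivalent to the canonical basis of $\ell^1$, then $\xi$ is invariant. In particular, every representation of $\Gamma$ on a Banach space not containing $\ell^1$ is trivial.
\end{theorem}

\begin{proof}
Consider the vectors $\eta$ such that $(\pi(h_n)\eta)_n$ has a weakly Cauchy subsequence whenever $h_n\in\Gamma$ and $\sup_n\|\pi(h_n)\|<\infty$. They form an invariant subspace, which is closed by a diagonal argument and contains $\xi$ by Theorem \ref{thm.Rosenthal}. So it suffices to show that $\pi$ is trivial when it is tame. Its restriction to $G$ is then tame too.

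The set $\Delta$ is dense in $\R_+$ or in $[0,1]$. Any two of its positive elements are thus joined by a chain, and all blocks of $\Omega$ are trivial. Let $\eta\in E_A$. By \eqref{eq.small} and Theorem \ref{thm.dissociation}, the vector
\[p_A\pi(g_n)\eta=p_Ap_{g_nA}\pi(g_n)\eta\]
is $G$-invariant for large $n$. It converges to $p_A\eta=\eta$, so $\eta$ is $G$-invariant. Since $\bigcup_AE_A$ is dense in $E$ and $G$ is dense in $\Gamma$, the representation is trivial.
\end{proof}

By complexification, the same holds for real Banach spaces. For the other complete Urysohn spaces, the unitary representations that remain are those attached to open blocks.

\begin{theorem}\label{thm.complete}
Let $\X$ be any complete separable ordinary Urysohn space. Every unitary representation of $\Gamma$ is a direct sum of irreducible ones. The irreducible ones are exactly the continuous extensions of the representations $\Ind_{G_{\{\bb\}}}^G(\sigma)$ of Theorem \ref{intro.unitary} for which all members of $\bb$ are open in the metric space $\Omega$.
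\end{theorem}

\begin{proof}
If $0$ is isolated in $\Delta$, then $\Omega=\X$ and $G=\Gamma$, so Theorem \ref{intro.unitary} applies directly. Assume that it is not. As $G$ is dense in $\Gamma$, restriction to $G$ changes neither closed invariant subspaces nor intertwiners. By Theorem \ref{intro.unitary}, it remains to decide which representations $\Ind_{G_{\{\bb\}}}^G(\sigma)$ extend continuously to $\Gamma$.

Singletons are not open. If $\bb$ contains one, then $g_n\bb\neq\bb$ for large $n$, by \eqref{eq.small}. So $g_n$ sends a function supported on $G_{\{\bb\}}$ to an orthogonal one, and there is no continuous extension.

The radius of any other block $\beta$ contains some $r>0$. So $\beta$ is open, and its stabilizer contains $\{g:d(a,ga)<r\}$ for $a\in\beta$. If $\bb$ consists of such blocks, then $G_\bb$ and its conjugates are open for the topology that $\Gamma$ induces on $G$. The induced representation is then continuous for this topology. It extends to $\Gamma$, as does any continuous homomorphism from a dense subgroup to a Polish group.
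\end{proof}

\begin{thebibliography}{99}
\bibitem{BJJ24} R. Barritault, C. Jahel, M. Joseph, \emph{Unitary representations of the isometry groups of Urysohn spaces}, arXiv:2410.01725.
\bibitem{BJJ25} R. Barritault, C. Jahel, M. Joseph, \emph{On dissociated infinite permutation groups}, arXiv:2504.14057.
\bibitem{Bekka} M. B. Bekka, \emph{Kazhdan's property (T) for the unitary group of a separable Hilbert space}, Geom. Funct. Anal. 13 (2003).
\bibitem{BT} I. Ben Yaacov, T. Tsankov, \emph{Weakly almost periodic functions, model-theoretic stability, and minimality of topological groups}, Trans. Amer. Math. Soc. 368 (2016), arXiv:1312.7757.
\bibitem{Conant} G. Conant, \emph{Distance structures for generalized metric spaces}, Ann. Pure Appl. Logic 168 (2017), arXiv:1502.05002.
\bibitem{DLPS} C. Delhomm\'e, C. Laflamme, M. Pouzet, N. Sauer, \emph{Divisibility of countable metric spaces}, European J. Combin. 28 (2007).
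\bibitem{Dixmier} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.
\bibitem{Dor} L. E. Dor, \emph{On sequences spanning a complex $\ell^1$ space}, Proc. Amer. Math. Soc. 47 (1975).
\bibitem{ET} D. Evans, T. Tsankov, \emph{Free actions of free groups on countable structures and property (T)}, Fund. Math. 232 (2016).
\bibitem{GM} E. Glasner, M. Megrelishvili, \emph{Banach representations and affine compactifications of dynamical systems}, in Asymptotic Geometric Analysis, Fields Inst. Commun. 68 (2013), arXiv:1204.0432.
\bibitem{Ibarlucia} T. Ibarluc\'ia, \emph{The dynamical hierarchy for Roelcke precompact Polish groups}, Israel J. Math. 215 (2016), arXiv:1405.4613.
\bibitem{Kesten} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959).
\bibitem{Melleray} J. Melleray, \emph{Topology of the isometry group of the Urysohn space}, Fund. Math. 207 (2010), arXiv:0907.0413.
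\bibitem{Neretin} Yu. A. Neretin, \emph{Groups of isometries of ultrametric Urysohn spaces and their unitary representations}, arXiv:2212.02607.
\bibitem{Pestov} V. Pestov, \emph{The isometry group of the Urysohn space as a L\'evy group}, Topology Appl. 154 (2007).
\bibitem{Rosendal} C. Rosendal, \emph{Equivariant geometry of Banach spaces and topological groups}, Forum Math. Sigma 5 (2017).
\bibitem{Rosenthal} H. P. Rosenthal, \emph{A characterization of Banach spaces containing $\ell^1$}, Proc. Nat. Acad. Sci. U.S.A. 71 (1974).
\bibitem{Sauer} N. Sauer, \emph{Distance sets of Urysohn metric spaces}, Canad. J. Math. 65 (2013), arXiv:1107.4794.
\bibitem{Slutsky} K. Slutsky, \emph{Non-genericity phenomena in ordered Fra\"iss\'e classes}, J. Symbolic Logic 77 (2012).
\bibitem{Tsankov} T. Tsankov, \emph{Unitary representations of oligomorphic groups}, Geom. Funct. Anal. 22 (2012).
\bibitem{Tsankov24} T. Tsankov, \emph{Non-singular and probability measure-preserving actions of infinite permutation groups}, preprint, 2024.
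\end{thebibliography}

\end{document}
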